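\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathds{1}}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
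\newcommand{\dd}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Vext}{V_{\rm ext}}
\newcommand{\ao}{\mathfrak{a}}
\newcommand{\GP}{{\rm GP}}
\newcommand{\op}{{\rm op}}
\newcommand{\eH}{e^{\rm H}_N}
\newcommand{\eB}{e_{\rm Bog}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Trapped bosons with an arbitrary repulsive interaction]{Optimal condensation and excitation spectrum for trapped bosons with an arbitrary repulsive interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider trapped bosons in the Gross--Pitaevskii regime, assuming only that the interaction is non-negative, even and of finite scattering length. Hard cores, slowly decaying tails and rough traps are allowed. We prove condensation with the optimal rate, find the limit of the number of particles outside the condensate in the ground state, and determine the ground state energy up to $o(1)$. We show that the excitation spectrum converges to Bogoliubov's, as Nam and Triay expected in this generality. We also find the exact condition on the tail of the interaction under which the Gross--Pitaevskii energy is accurate to order one. The proof writes the Hamiltonian, up to small errors, as a constant plus two squares, and uses this for both the lower and the upper bound.
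\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A dilute Bose gas is expected to feel its interaction only through the scattering length. The standard example is the gas of hard spheres, yet the sharp results on trapped condensates have so far required an integrable, rapidly decaying potential. In this paper we prove them for every repulsive potential whose scattering length is finite.

The Hamiltonian of $N$ bosons in the Gross--Pitaevskii regime is
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N\big(-\Delta_{x_j}+\Vext(x_j)\big)+\sum_{i<j}V_N(x_i-x_j),\qquad V_N=N^2V(N\cdot).
\end{equation}
We make the following two assumptions throughout, with the convention $\infty\cdot0=0$.
\begin{itemize}
\item[(A1)] $\Vext:\R^3\to[0,\infty]$ is locally integrable on a non-empty connected open set $\Lambda\subseteq\R^3$, equals $+\infty$ outside $\Lambda$, and tends to $+\infty$ as $|x|\to\infty$.
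\item[(A2)] $V:\R^3\to[0,\infty]$ is measurable and even, and its scattering length, defined by
\begin{equation}\label{eq:scat}
8\pi\ao=\inf\Big\{\int_{\R^3}2|\nabla\omega|^2+V|1-\omega|^2:\ \omega\in\dot H^1(\R^3)\Big\},
\end{equation}
satisfies $0<\ao<\infty$.
\end{itemize}
The operator $H_N$ is defined by its closed quadratic form on the symmetric functions in $H^1(\R^{3N})$ with finite potential energy. It acts in the $L^2$-closure of this domain, and operator inequalities are meant as inequalities of forms. Its eigenvalues are denoted by $E_N=\lambda_1(H_N)\le\lambda_2(H_N)\le\dots$. We write $e_\GP$ and $\ph_\GP\ge0$ for the minimum and the minimizer of
\[
\cE_\GP(u)=\int_{\R^3}\big(|\nabla u|^2+\Vext|u|^2+4\pi\ao|u|^4\big),\qquad\|u\|_2=1.
\]

Lieb, Seiringer and Yngvason \cite{LSY} proved that $E_N/N\to e_\GP$, and Lieb and Seiringer \cite{LS} proved that all but $o(N)$ particles of the ground state occupy $\ph_\GP$. These results allow hard spheres. Boccato, Brennecke, Cenatiempo and Schlein improved both errors to $O(1)$ and computed the excitation spectrum for the gas on a torus with $V\in L^3$ \cite{BBCS1,BBCS2}. For trapped gases, Nam, Napi\'orkowski, Ricaud and Triay \cite{NNRT} proved
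\begin{gather}
|E_N-Ne_\GP|\le C,\label{eq:old1}\\
H_N\ge Ne_\GP+C^{-1}\sum_{i=1}^N\big(\1-|\ph_\GP\ra\la\ph_\GP|\big)_{x_i}-C\label{eq:old2}
\end{gather}
for $V\in L^1$ with small scattering length and a class of $C^1$ traps. Brennecke, Schlein and Schraven \cite{BSS1} removed the smallness condition for $V\in L^3$. The excitation spectrum in a trap, conjectured by Grech and Seiringer \cite{GS}, was then derived by Nam and Triay \cite{NT} for $V\in L^1$, and in \cite{BSS2}, together with the energy up to $o(1)$, for $V\in L^3$. In these works $V$ is radial and compactly supported, and in \cite{BSS1,BSS2,NT} the trap grows at most exponentially. Recently Reichmann and Triay \cite{RT} treated, on the torus, even potentials $V\in L^1$ with $\int_{|x|>t}V=O(t^{-\gamma})$ for some $\gamma>1$.

Nam and Triay stated in \cite{NT} that their result should hold whenever $V\ge0$ has finite scattering length. As far as we know this has remained open, as have \eqref{eq:old1} and \eqref{eq:old2} for hard spheres. For hard spheres on the torus, a second order upper bound is proved in \cite{BCOPS}. In the thermodynamic limit, the Lee--Huang--Yang formula is now known for hard cores \cite{FS2,BBCOS1,BBCOS2}, and condensation and the depletion formula have been announced in \cite{OAI}. Those results concern quantities per unit volume and do not resolve individual eigenvalues.

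\subsection*{Main result}
We will see that \eqref{eq:old1} and \eqref{eq:old2} fail when $V$ decays slowly, so the general statement needs a slightly different functional. Let $\omega$ be the minimizer in \eqref{eq:scat}. Then $g=-2\Delta\omega$ is a non-negative measure of mass $8\pi\ao$, which equals $V(1-\omega)$ on open sets where $V$ is integrable. Let $G_N$ be the image of $g$ under $x\mapsto x/N$. We write $\eH$ for the minimum and $\ph_N\ge0$ for any minimizer of the Hartree functional
\[
\cE_N(u)=\int_{\R^3}\Big(|\nabla u|^2+\Vext|u|^2+\frac12(G_N*|u|^2)|u|^2\Big),\qquad\|u\|_2=1.
\]
We always have $\eH\to e_\GP$ and $\ph_N\to\ph_\GP$. Let $D_\infty=-\Delta+\Vext+8\pi\ao\ph_\GP^2-\mu_\infty$, where $\mu_\infty$ is such that $D_\infty\ph_\GP=0$. On $\{\ph_\GP\}^\perp\subset L^2(\Lambda)$ we define
\[
\sE_\infty=\big(D_\infty^{1/2}(D_\infty+16\pi\ao\ph_\GP^2)D_\infty^{1/2}\big)^{1/2},\qquad
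\kappa_\infty=\tfrac12\big(D_\infty^{-1/2}\sE_\infty D_\infty^{-1/2}-1\big).
\]
The eigenvalues of $\sE_\infty$ are denoted by $0<\se_1\le\se_2\le\dots$.

\begin{theorem}[Optimal condensation and Bogoliubov theory]\label{thm:main}
Assume {\rm(A1)} and {\rm(A2)}. Then the following holds as $N\to\infty$.
\begin{itemize}
\item[(i)] There is a number $\eB$, depending only on $\ao$ and $\Vext$, such that
\[
E_N=N\eH+\eB+o(1).
\]
\item[(ii)] There is a constant $C>0$ such that, for all large $N$,
\[
H_N\ge E_N+C^{-1}\sum_{i=1}^N\big(\1-|\ph_N\ra\la\ph_N|\big)_{x_i}-C.
\]
\item[(iii)] If $\gamma_N$ is the one-body density matrix of a ground state, with $\Tr\gamma_N=N$, then
\[
N-\la\ph_N,\gamma_N\ph_N\ra\ \longrightarrow\ \Tr\frac{\kappa_\infty^2}{1+2\kappa_\infty}\in(0,\infty).
\]
\item[(iv)] For every $j$, $\lambda_j(H_N)-E_N$ converges to the $j$-th smallest of the finite sums $\sum_in_i\se_i$ with $n_i\in\{0,1,2,\dots\}$, counted with multiplicity.
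\end{itemize}
\end{theorem}

The number $\eB$ is defined in \eqref{eq:eBog}. Part (iii) shows that the rate in (ii) is optimal. Part (iv) is the convergence expected in \cite{NT}. Unlike \cite{BSS2,NT}, we give no rate for the $o(1)$ errors.

The theorem determines exactly when the bounds of \cite{NNRT} hold.

\begin{corollary}\label{cor:GP}
Assume {\rm(A1)} and {\rm(A2)}. Each of the bounds \eqref{eq:old1} and \eqref{eq:old2} holds, with some $C>0$ and for all large $N$, if and only if
\begin{equation}\label{eq:tail}
g(\{|x|>t\})=O(t^{-1})\qquad\text{as }t\to\infty.
\end{equation}
If $g(\{|x|>t\})=o(t^{-1})$, then Theorem \ref{thm:main} holds with $e_\GP,\ph_\GP$ in place of $\eH,\ph_N$.
\end{corollary}

Since $g(\{|x|>t\})\le\int_{|x|>t}V$, the last statement covers hard spheres of any radius. If $V(x)=|x|^{-s}$ for large $|x|$, with $s>3$, then $g(\{|x|>t\})$ is of order $t^{3-s}$, so \eqref{eq:old1} and \eqref{eq:old2} hold exactly when $s\ge4$.

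\subsection*{Proof strategy}
Let $\cN$ be the number of particles outside $\ph_N$. The proof has three main steps.
\begin{itemize}
\item We write $H_N=N\eH+\eB+\cS+\cV+\text{errors}$, where $\cS$ and $\cV$ are squares and the errors are small when $\cN\ll N$. The potential square $\cV$ is that of \cite{NNRT}, which goes back to \cite{BFS,FS1}, with a larger projection. This projection, and the idea of completing a square in the kinetic energy too, come from Brooks \cite{Brooks}; see also \cite{BBCO}. We build the exact Bogoliubov kernel into $\cS$, so that no further diagonalization is needed.
\item States with $\cN$ of order $N$ are excluded by a leading order bound, as in \cite{BBCS1,BSS1}. The usual localization in $\cN$ \cite{LNSS} fails here, because functions of $\cN$ destroy the hard core condition. We localize the interaction of each pair according to the number of excitations among the \emph{other} particles.
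\item For the upper bound we use a Jastrow state \cite{Jastrow}, as in \cite{BCOPS}. We do not have to compute its energy. It suffices to show that both squares are small, and this follows from moment bounds for sums of independent random variables.
\end{itemize}
Parts (iii) and (iv) then follow by compactness in Fock space, with excited trial states obtained by multiplying the true ground state by explicit functions.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{sec:pre} treats the one- and two-body problems. The lower and upper bounds in Sections \ref{sec:low} and \ref{sec:upp} give (i) and (ii). Section \ref{sec:spec} contains the proofs of (iii), (iv) and Corollary \ref{cor:GP}.

\section{Preliminaries}\label{sec:pre}

We usually drop the index $N$. Convergence refers to $N\to\infty$, and limits carry the index $\infty$. The constants $c,C>0$ depend only on $V$ and $\Vext$ unless a subscript says otherwise. The number $N$ is always large, depending on all other parameters, and $o(1)$ is understood with those parameters fixed. We identify kernels with integral operators, so that $\|t\|_2$ is the Hilbert--Schmidt norm. Subscripts such as $D_1$ or $W_{1j}$ indicate the variables on which an operator acts. Finally, $\la A\ra_\Psi=\la\Psi,A\Psi\ra$, also when $\Psi$ is not normalized.

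\subsection{Scattering length}
For compactly supported $V$, the next lemma is in \cite[Section 2]{BBCOS2}.

\begin{lemma}\label{lem:scat}
Problem \eqref{eq:scat} has a unique minimizer $\omega=1-f$. It is even, $0\le\omega\le1$, and
\begin{equation}\label{eq:EL}
2\int\nabla\omega\cdot\nabla h=\int Vfh\qquad\text{for all }h\in H^1(\R^3)\text{ with }\int V|h|^2<\infty.
\end{equation}
Moreover $g=-2\Delta\omega$ is a non-negative measure of mass $8\pi\ao$, and $\omega=(8\pi|x|)^{-1}*g$.
\end{lemma}

\begin{proof}
The first assertions follow from lower semicontinuity, strict convexity and truncation. Comparing $\omega$ with $\min(\omega+th,1)$, where $0\le h\in C_c^\infty$ and $t\downarrow0$, gives $g\ge0$. Let $\zeta_n=\zeta(\cdot/n)$, where $0\le\zeta\in C_c^\infty$ equals $1$ on the unit ball. Taking $h=f\zeta_n$ in \eqref{eq:EL} gives
\[
\int(2|\nabla\omega|^2+Vf^2)\zeta_n=\int\zeta_n\,\dd g+\int\omega^2\Delta\zeta_n.
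\]
The last term is bounded by $C\|\omega\|_{L^6(|x|>n)}^2\to0$, so $g$ has mass $8\pi\ao$. Liouville's theorem gives the formula for $\omega$.
\end{proof}

Let $f_N=f(N\cdot)$, $\omega_N=\omega(N\cdot)$, $G=G_N$ and $\Omega=N\omega_N=(8\pi|x|)^{-1}*G$. Then $G\to8\pi\ao\delta_0$ weakly and $\Omega\to\ao/|x|$ in $L^2_{\rm loc}$. By Lemma \ref{lem:scat}, $\omega\in L^q$ for all $q>3$. Scaling and the inequalities of Minkowski and Hardy give
\begin{gather}
\|\nabla\Omega\|_2\le CN^{1/2},\qquad\|\Omega\|_q\le C_qN^{1-3/q}\quad(q>3),\qquad\|\Omega(\cdot-y)\psi\|_2\le C\|\nabla\psi\|_2,\label{eq:Om1}\\
\big\|(\Omega^2+|\nabla\Omega|^{10/7})*\rho\big\|_\infty\le C(\|\rho\|_1+\|\rho\|_\infty).\label{eq:Om2}
\end{gather}
In two variables, $\Omega$, $f_N$, $V_N$ and $G$ are evaluated at $x-y$.

\subsection{Gross--Pitaevskii theory}\label{sec:GP}
Let $\gH=L^2(\Lambda)$. Let $\cQ_n\subset H^1(\R^{3n})$ be the form domain of $\sum_{j\le n}(-\Delta+\Vext)_j$, with its form norm, and $\cQ=\cQ_1$. The embeddings $\cQ_n\subset L^2$ and $\cQ\subset L^4$ are compact, so minimizers $\ph=\ph_N\ge0$ exist. They satisfy $D\ph=0$, where
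\[
D=-\Delta+\Vext+U-\mu,\qquad U=G*\ph^2,\qquad\mu=\eH+\tfrac12\bar U,\qquad\bar U=\int U\ph^2.
\]
By (A1), $e^{-tD}$ is positivity improving on $\gH$. Hence $\ph>0$ a.e.\ in $\Lambda$, and $\ph$ is the unique ground state of $D$. Young's inequality gives $\cE_N\le\cE_\GP$. Thus $\mu\le C$, and $\ph\le e^\mu e^\Delta\ph$ gives $\|\ph\|_\infty+\|U\|_\infty\le C$. The same applies to $\ph_\infty=\ph_\GP$, which is unique because
\begin{equation}\label{eq:GPgap}
\cE_\GP(u)-e_\GP=\la u,D_\infty u\ra+4\pi\ao\int(|u|^2-\ph_\GP^2)^2\qquad(\|u\|_2=1).
\end{equation}
By compactness and lower semicontinuity, $\eH\to e_\GP$ and $\ph\to\ph_\GP$ in $\cQ$. It follows that $U\to8\pi\ao\ph_\GP^2$ in $L^p$ for $1\le p<\infty$, and that $D\to D_\infty$ in norm as operators $\cQ\to\cQ^*$.

Put $P=|\ph\ra\la\ph|$, $Q=\1-P$ and $\gH_+=Q\gH$. Operators on $\gH_+$ are extended by zero. Then $D\ge cQ$, and the compact operators $D^{-1}$ converge in norm.

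If $u\in H^1_{\rm loc}$ is bounded and $\ph\nabla u\in L^2$, then $\la u\ph,Du\ph\ra=\int\ph^2|\nabla u|^2$. Let $\cT=C_c^\infty(\R^3;\R)+\R$. We claim that $\ph\cT$ spans a dense subspace of $\cQ$, also for $N=\infty$. Indeed, the functions $\psi=(D+1)^{-1}(h\ph)$ with $h\in L^\infty$ are dense and satisfy $|\psi|\le\|h\|_\infty\ph$. For such $\psi$ we have $u_t=\psi/(\ph+t)\in H^1\cap L^\infty$, and $u_t\ph\to\psi$ in $\cQ$ as $t\downarrow0$ by dominated convergence. It remains to cut off and mollify $u_t$. Consequently $\partial(u\ph)=\ph\nabla u$ extends to an operator $\partial$ on $\cQ$ with
\[
\|\partial\psi\|=\|D^{1/2}\psi\|.
\]

\subsection{The Bogoliubov kernel}
Let $K\psi=Q(\ph\,G*(\ph Q\psi))$. These operators are uniformly bounded and converge strongly to $K_\infty=8\pi\ao Q_\infty\ph_\GP^2Q_\infty\ge0$. Hence $\widetilde K=D^{-1/2}KD^{-1/2}$ converges in norm to a non-negative operator. On $\gH_+$ we define
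\[
\sE=\big(D(1+2\widetilde K)D\big)^{1/2},\qquad 1+2\kappa=D^{-1/2}\sE D^{-1/2}.
\]
We have $\frac12D^2\le\sE^2\le CD^2$, so $2^{-1/2}\le1+2\kappa\le C$ by operator monotonicity. Likewise $\kappa_\infty\ge0$. All these operators are real. The identity $(1+2\kappa)D(1+2\kappa)=D+2K$ holds in the sense of forms on $\cQ$, and reads
\begin{equation}\label{eq:Ric}
D\kappa+\kappa D+2Z=K,\qquad\text{where }Z=YY^*,\quad Y=\kappa D^{1/2}.
\end{equation}
A related Riccati equation for the pair kernel is studied in \cite{GMS}.

\begin{lemma}\label{lem:Y}
We have $\|Y\|_{\gS^4}\le C$, and $Y\to Y_\infty$ in operator norm. In particular $\kappa\to\kappa_\infty$ in operator norm, and $Z\to Z_\infty$ weakly in $L^2(\R^6)$.
\end{lemma}

\begin{proof}
If $Du=\lambda u$ and $\sE v=\se v$ in $\gH_+$, then $(\se^2-\lambda^2)\la u,v\ra=2\lambda^{1/2}\la u,KD^{1/2}v\ra$. Since $2Y=D^{-1/2}(\sE-D)$, this gives $(\lambda+\se)\la u,Yv\ra=\la u,KD^{1/2}v\ra$, that is,
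\begin{equation}\label{eq:Y}
Y=\int_0^\infty e^{-tD}KD^{1/2}e^{-t\sE}\,\dd t.
\end{equation}
From $D^{-1}\le C(1-\Delta)^{-1}$, operator monotonicity and the Kato--Seiler--Simon inequality $\|h_1(-i\nabla)h_2(x)\|_{\gS^4}\le C\|h_1\|_4\|h_2\|_4$ \cite[Theorem 4.1]{Simon}, we get $\|D^{-2/5}\ph(x)\|_{\gS^4}\le C$. Also $\|D^{1/2}\sE^{-1/2}\|_\op\le C$. The integrand in \eqref{eq:Y} is therefore bounded in $\gS^4$ by $Ct^{-2/5}t^{-1/2}e^{-ct}$. It converges in operator norm for each $t$, because
\[
D^{1/2}e^{-t\sE}=D^{-1/2}(1+2\widetilde K)^{-1}D^{-1}\,\sE^2e^{-t\sE}
\]
and $\sE^2e^{-t\sE}$ is a continuous function of $\sE^{-2}=D^{-1}(1+2\widetilde K)^{-1}D^{-1}$.
\end{proof}

\subsection{The two-body problem}
Fix a finite-dimensional subspace $\cA\subset\cT$. Let $R$ be the orthogonal projection onto the span of $Q(\ph\cA)$, and let $R^\perp=Q-R$. By the Gram--Schmidt procedure, $R\gH$ has an orthonormal basis $\psi_1,\dots,\psi_n$ such that each $\psi_\alpha/\ph$ converges in $\cA+\R$. We put
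\[
\eta_0=\ph\otimes\ph,\qquad\eta_\alpha=\frac{\psi_\alpha\otimes\ph+\ph\otimes\psi_\alpha}{\sqrt2},\qquad\Pi=\sum_{\alpha=0}^n|\eta_\alpha\ra\la\eta_\alpha|,\qquad\Pi'=\1-Q\otimes Q.
\]
On symmetric functions, $\Pi=P\otimes P+P\otimes R+R\otimes P$.

For $\eta$ in the range of $\Pi$ we define $G\eta\in\cQ_2^*$ by
\[
\la\psi,G\eta\ra=\int_{\R^6}\nabla(\bar\psi\eta)\cdot\nabla\Omega=2\int_{\R^3}\nabla h\cdot\nabla\Omega,\qquad h(z)=\int(\bar\psi\eta)(y+z,y)\,\dd y.
\]
By \eqref{eq:Om1} and $\ph\in H^1\cap L^\infty$, we have $\|G\eta_\alpha\|_{\cQ_2^*}\le C_\cA N^{1/2}$. The Cauchy--Schwarz inequality gives $h\in H^1$ and $\int V_N|h|^2\le C_\eta\int V_N|\psi|^2$. Hence \eqref{eq:EL} implies
\begin{equation}\label{eq:EL2}
\la\psi,G\eta\ra=N\int_{\R^6}V_Nf_N\bar\psi\eta\qquad\text{if }\psi\in\cQ_2\text{ and }\int V_N|\psi|^2<\infty.
\end{equation}
If $\psi$ is a product function, then $h\in C_0(\R^3)$ and $\la\psi,G\eta\ra=\int h\,\dd G$. Our definition is thus consistent with the operator $\Pi'G\Pi'$ given by
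\[
\la u\otimes\ph,G\,u'\otimes\ph\ra=\la u,Uu'\ra,\qquad\la u\otimes\ph,G\,\ph\otimes u'\ra=\la u\ph,G*(\ph u')\ra
\]
and by symmetry in the two variables. This operator is uniformly bounded and converges strongly. Let $\cL=D_1+D_2$ and
\[
w_\alpha=\cL^{-1}\big((Q\otimes Q)G\eta_\alpha-2\delta_{\alpha0}Z\big)\in\cQ_2\cap(\gH_+\otimes\gH_+),\qquad W=\sum_{\alpha=0}^n|w_\alpha\ra\la\eta_\alpha|.
\]
The kernels $w_\alpha$ are real and symmetric.

\begin{lemma}\label{lem:two}
We have $w_0=\kappa$ and $\|D^{1/2}w_\alpha\|_{\gS^4}\le C_\cA$. The functions $r_\alpha=\Omega\eta_\alpha-w_\alpha$ converge in $\cQ_2$. In particular $w_\alpha$ converges in $L^2$ and $\|D^{1/2}w_\alpha\|_2\le C_\cA N^{1/2}$. The numbers
\[
M_{\alpha\beta}=\la\Omega\eta_\alpha,G\eta_\beta\ra-\la w_\alpha,\cL w_\beta\ra
\]
converge, and their limits depend on $V$ only through $\ao$.
\end{lemma}

\begin{proof}
The distribution $(Q\otimes Q)G\eta_\alpha$ is the kernel of an operator $K_\alpha$, which is $Q\ph(x)$ times a uniformly bounded operator, and $K_0=K$. So \eqref{eq:Ric} gives $w_0=\kappa$. For $\alpha\ge1$ we have $w_\alpha D^{1/2}=\int_0^\infty e^{-tD}K_\alpha D^{1/2}e^{-tD}\dd t$, which is estimated like \eqref{eq:Y}.

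Write $\cL=-\Delta_{\R^6}+\mathcal W$ and $B_\alpha=\cL(\Omega\eta_\alpha)-G\eta_\alpha$. For real $\psi\in\cQ_2$,
\begin{equation}\label{eq:B}
\la\psi,B_\alpha\ra=\int\Omega\,(\nabla\psi\cdot\nabla\eta_\alpha+\mathcal W\psi\eta_\alpha)-\int\psi\,\nabla\eta_\alpha\cdot\nabla\Omega.
\end{equation}
Since $\nabla_x\Omega=-\nabla_y\Omega$, an integration by parts turns the last integral into
\[
\int\Omega\,\big(\nabla_y\psi\cdot\nabla_x\eta_\alpha+\nabla_x\psi\cdot\nabla_y\eta_\alpha+2\psi\,\nabla_x\cdot\nabla_y\eta_\alpha\big).
\]
By the Hardy bound in \eqref{eq:Om1} and density, $\Omega\eta_\alpha$, $\Omega\nabla\eta_\alpha$ and $\Omega\Vext^{1/2}\eta_\alpha$ converge in $L^2(\R^6)$, and $\Omega\nabla_x\cdot\nabla_y\eta_\alpha$ converges in $H^{-1}(\R^6)$. Hence $B_\alpha$ converges in $\cQ_2^*$. Now
\[
\cL r_\alpha=B_\alpha+B'_\alpha,\qquad B'_\alpha=\Pi'G\eta_\alpha+2\delta_{\alpha0}Z,\qquad\la\eta_0,r_\alpha\ra=\la\eta_0,\Omega\eta_\alpha\ra.
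\]
Here $B'_\alpha$ converges weakly in $L^2$, hence strongly in $\cQ_2^*$. Since $(\cL+|\eta_0\ra\la\eta_0|)^{-1}:\cQ_2^*\to\cQ_2$ converges in norm, $r_\alpha$ converges in $\cQ_2$.

Finally we insert $w_\alpha=\Omega\eta_\alpha-r_\alpha$ in $M_{\alpha\beta}$ and use \eqref{eq:B} with $\psi=\Omega\eta_\beta$. The terms containing $\nabla\Omega$ cancel, and we find
\begin{equation}\label{eq:M}
M_{\alpha\beta}=\int\Omega^2(\nabla\eta_\alpha\cdot\nabla\eta_\beta+\mathcal W\eta_\alpha\eta_\beta)+\la B'_\alpha,\Omega\eta_\beta\ra+\la\Omega\eta_\alpha,B'_\beta\ra-\la r_\alpha,\cL r_\beta\ra.
\end{equation}
Each term converges to its value for $\Omega=\ao/|x|$, $G=8\pi\ao\delta_0$ and $\ph=\ph_\GP$.
\end{proof}

The number $M_{00}$ does not depend on $\cA$. We define
\begin{equation}\label{eq:eBog}
\eB=\frac12\lim_{N\to\infty}M_{00}-4\pi\ao\int\ph_\GP^4,\qquad E_N^0=N\eH+\eB.
\end{equation}
We call $\cA$ \emph{$\eps$-fine} if
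\begin{equation}\label{eq:fine}
\|R^\perp D^{-1/2}\|_\op+\|R^\perp\kappa\|_2+\|R^\perp Y\|_\op<\eps
\end{equation}
for $N=\infty$, and hence for large $N$. Such spaces exist for every $\eps>0$, by compactness of the three operators and the density of $\ph_\GP\cT$. They remain $\eps$-fine when enlarged.

\subsection{Fock space formalism}
We write $\dG(A)=\sum_iA_i$ and $\cN=\dG(Q)$. Every symmetric $\Psi\in\gH^{\otimes N}$ has a unique decomposition $\sum_k\ph^{\otimes(N-k)}\otimes_s\xi^{(k)}$ with $\xi^{(k)}\in\gH_+^{\otimes_sk}$. The map $\bU_N\Psi=\bigoplus_k\xi^{(k)}$ is an isometry into the bosonic Fock space $\cF(\gH)$, and it turns $\cN$ into the number operator, also denoted by $\cN$ \cite{LNSS}.

Let $v_j$ be a real orthonormal eigenbasis of $\sE_\infty$ and $y_j=D_\infty^{1/2}v_j$. On $\cF_+=\cF(Q_\infty\gH)$, with creation and annihilation operators $a^*$ and $a$, we put
\[
c_j=a((1+\kappa_\infty)y_j)+a^*(\kappa_\infty y_j),\qquad\bH=\sum_jc_j^*c_j.
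\]
The vectors $z_j=\se_j^{-1/2}(1+2\kappa_\infty)^{1/2}y_j$ form an orthonormal basis of $Q_\infty\gH$. With the Hilbert--Schmidt operator $\mathsf t=\frac12\log(1+2\kappa_\infty)$ we have $\se_j^{-1/2}c_j=a(\cosh(\mathsf t)z_j)+a^*(\sinh(\mathsf t)z_j)$. This Bogoliubov transformation is unitarily implemented \cite{Shale}. Hence the eigenvalues of $\bH$ are the sums $\sum_in_i\se_i$, and its unique ground state $\xi_0$ satisfies
\begin{equation}\label{eq:xi0}
c_j\xi_0=0,\qquad\la\xi_0,\cN\xi_0\ra=\Tr\sinh^2(\mathsf t)=\Tr\frac{\kappa_\infty^2}{1+2\kappa_\infty}.
\end{equation}
The trace is positive by \eqref{eq:Ric}, since $K_\infty\ne0$.

We end with two counting estimates for symmetric $\Psi$. An operator $T$ on at most three particles has \emph{degree} $p+q$ if $T=\Gamma T\Gamma'$, where $\Gamma$ and $\Gamma'$ are tensor products of $P$'s and $Q$'s with $p$ and $q$ factors $Q$. Then $T$ shifts $\cN$ by $p-q$, and $\|\Gamma\Psi\|^2\le(k/N)^p\|\Psi\|^2$ if $\cN\Psi=k\Psi$. Therefore
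\begin{equation}\label{eq:count}
|\la T\ra_\Psi|\le C\|T\|_\op\big\la((\cN+1)/N)^{(p+q)/2}\big\ra_\Psi.
\end{equation}
Next let $T=|t\ra\la\eta_\alpha|$ and $T'=|t'\ra\la\eta_\beta|$, where $t=Q_2t$ and $t'=Q_2t'$ are real, possibly vector-valued, kernels. Writing out the integrals shows that
\begin{equation}\label{eq:three}
T_{12}^*T'_{13}=Q_3T_{12}^*T'_{13}Q_2,\qquad\|T_{12}^*T'_{13}\|_\op\le\|t\|_\op\|t'\|_\op,
\end{equation}
and that $\la T_{12}^*T_{13}\ra_\Psi=\la P_1P_2(t^*t)_3\ra_\Psi$ if $\alpha=0$. Expanding the square, we obtain
\begin{equation}\label{eq:sum}
\frac1N\Big\|\sum_{j\ge2}T_{1j}\Psi\Big\|^2\le
\begin{cases}
\big\la\|t\|_2^2+\dG(t^*t)\big\ra_\Psi,&\alpha=0,\\[2pt]
CN^{-1}\big\la\|t\|_2^2(\cN+1)+\|t\|_\op^2(\cN+1)^2\big\ra_\Psi,&\alpha\ge1.
\end{cases}
\end{equation}

\section{Lower bound}\label{sec:low}

The aim of this section is the following estimate, with $E_N^0$ from \eqref{eq:eBog}.

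\begin{lemma}[Lower bound]\label{lem:low}
We have $E_N\ge E_N^0-o(1)$ and $H_N\ge E_N^0+C^{-1}\cN-C$.
\end{lemma}

\subsection{Completing the squares}
For symmetric $\psi\in\cQ_2$ we put
\[
v(\psi)=2\Re\la\psi,G\Pi\psi\ra-\la f_N\Pi\psi,G\Pi\psi\ra.
\]
If $\int V_N|\psi|^2<\infty$, we can apply \eqref{eq:EL2} to $\psi$ and to $f_N\Pi\psi$. This gives
\begin{equation}\label{eq:sq}
N\int V_N|\psi|^2=v(\psi)+N\int V_N|\psi-f_N\Pi\psi|^2.
\end{equation}
Hence $H_N=\widetilde H+\cV$ on the form domain of $H_N$, where
\[
\widetilde H=N\mu+\dG(D-U)+\frac{N-1}2v_{12},\qquad
\la\cV\ra_\Psi=\binom N2\int V_N(x_1-x_2)\big|\Psi-(f_N\Pi)_{12}\Psi\big|^2.
\]
The form $\widetilde H$ is finite for all symmetric $\Psi\in\cQ_N$, whether or not they vanish on the hard cores. So is the second square,
\[
\la\cS\ra_\Psi=N\|D_1^{1/2}\Xi\Psi\|^2,\qquad\Xi=Q_1+\kappa_1+\frac1N\sum_{j\ge2}W_{1j}.
\]
Errors will be measured by $\cR=N^{-1/2}(\cN+1)^{3/2}$.

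\begin{lemma}\label{lem:sq}
Let $\cA$ be $\eps$-fine, with $\eps\le1$. For symmetric $\Psi\in\cQ_N$,
\begin{align}
\la\cN\ra_\Psi&\le C\big(N\|\Xi\Psi\|^2+\|\Psi\|^2\big)+C_\cA\la\cR\ra_\Psi\le C\la\cS+1\ra_\Psi+C_\cA\la\cR\ra_\Psi,\label{eq:coer}\\
\la\dG(R^\perp)\ra_\Psi&\le C\eps^2\la\cS+1\ra_\Psi+C_\cA\la\cR\ra_\Psi,\label{eq:high}\\
\big|\la\widetilde H-E_N^0-\cS\ra_\Psi\big|&\le C\eps^2\la\cS+1\ra_\Psi+C_\cA\la\cR\ra_\Psi.\label{eq:id}
\end{align}
\end{lemma}

\begin{proof}
For $A\in\{Q,R^\perp\}$, \eqref{eq:sum} gives
\[
\sqrt N\|(A(1+\kappa))_1\Psi\|\le\sqrt N\|A_1\Xi\Psi\|+\sqrt N\|(A\kappa)_1\Psi\|+\|A\kappa\|_2\|\Psi\|+C_\cA N^{-1/2}\|(\cN+1)\Psi\|.
\]
Since $2^{-1/2}\le1+2\kappa\le C$, we have $|\kappa|\le(1-c)(1+\kappa)$. So for $A=Q$ the second term on the right can be absorbed, which proves \eqref{eq:coer}. For $A=R^\perp$ we get \eqref{eq:high} from \eqref{eq:fine} and \eqref{eq:coer}.

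To prove \eqref{eq:id}, we write $A\approx B$ if $|\la A-B\ra_\Psi|\le C_\cA\la\cR\ra_\Psi$ for symmetric $\Psi$. By \eqref{eq:count}, an operator $T$ with $\|T\|_\op\le C_\cA$ satisfies $T\approx0$ if its degree is at least one, and $NT\approx0$ if its degree is at least three.

\subsubsection*{Analysis of $\cS$}
Expanding the square gives four terms:
\begin{multline*}
\cS=\dG\big((1+\kappa)D(1+\kappa)\big)+2(N-1)\Re\,(1+\kappa_1)D_1W_{12}\\
+\frac{N-1}{2N}(W^*\cL W)_{12}+\frac{(N-1)(N-2)}N\,W_{12}^*D_1W_{13}.
\end{multline*}
The first is $\dG(D+K-Z)$ by \eqref{eq:Ric}. In the second, symmetry lets us replace $2D_1W$ by $\cL W=(Q\otimes Q)G\Pi-2|Z\ra\la\eta_0|$, while
\[
2\kappa_1D_1W=2|Z\ra\la\eta_0|+2\sum_{\alpha\ge1}|YD^{1/2}w_\alpha\ra\la\eta_\alpha|.
\]
The terms with $Z$ cancel. The sum over $\alpha\ge1$ has degree three, and it is bounded because $\|YD^{1/2}w_\alpha\|_2\le\|Y\|_{\gS^4}\|D^{1/2}w_\alpha\|_{\gS^4}$. To the fourth term we apply \eqref{eq:three} with $t=D^{1/2}w_\alpha$ and $t'=D^{1/2}w_\beta$. The part $\alpha=\beta=0$ is $\approx NP_1P_2Z_3\approx\dG(Z)$, and all other parts have degree at least three. Thus
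\begin{equation}\label{eq:S}
\cS\approx\dG(D+K)+(N-1)\Re\big((Q\otimes Q)G\Pi\big)_{12}+\frac{N-1}{2N}(W^*\cL W)_{12}.
\end{equation}

\subsubsection*{Analysis of $\widetilde H$}
Let $\Pi''=P\otimes R^\perp+R^\perp\otimes P$. Since $f_N=1-\Omega/N$, on symmetric functions
\[
v=2\Re\,(Q\otimes Q)G\Pi+\Pi'G\Pi'-\Pi''G\Pi''+N^{-1}(\Omega\Pi)^*G\Pi.
\]
Consider the bounded operator $T=\Pi'G\Pi'-U_1-U_2+\bar U$. Its only non-zero blocks of degree at most two are $(Q\otimes P)G(P\otimes Q)$ and its adjoint. Each has expectation $\la K_1P_2\ra_\Psi$. Therefore
\[
\frac N2\bar U-\dG(U)+\frac{N-1}2\Pi'G\Pi'=\frac{N-1}2T-\frac12(U_1+U_2-\bar U)\approx\dG(K)-\frac12\bar U.
\]

\subsubsection*{Conclusion}
Subtracting \eqref{eq:S} and using $\mu=\eH+\frac12\bar U$, we get
\[
\widetilde H-\cS\approx N\eH-\frac12\bar U+\frac{N-1}{2N}\sum_{\alpha,\beta}M_{\alpha\beta}|\eta_\alpha\ra\la\eta_\beta|-\frac{N-1}2\Pi''G\Pi''.
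\]
By Lemma \ref{lem:two}, the term with $M_{\alpha\beta}$ is $\approx\frac12M_{00}$, and $\frac12(M_{00}-\bar U)\to\eB$. The last term lies between $\pm C\dG(R^\perp)$, with $C$ independent of $\cA$. Now \eqref{eq:id} follows from \eqref{eq:high}.
\end{proof}

\subsection{A leading order bound}
Let $V'=\min(V,\log N)\1(|x|\le\log N)$, and let $H_N'$ be the Hamiltonian \eqref{eq:HN} with $V_N$ replaced by $V_N'=N^2V'(N\cdot)$. The next proof adapts ideas of Dyson \cite{Dyson}, Lieb--Yngvason \cite{LY} and Lieb--Seiringer \cite{LS} to our assumptions.

\begin{lemma}\label{lem:lead}
For every $0<\tau\le1/8$ and all large $N$,
\[
H_N'\ge N\eH+c\,\cN+\tau\dG(D)-C\tau N.
\]
\end{lemma}

\begin{proof}
Let $\ell=N^{-1/3}/\log N$, and let $\theta_r$ be the indicator function of the ball $B_r$ divided by its volume.

\subsubsection*{Two one-body inequalities}
First, uniformly in $u\in H^1(B_\ell)$,
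\begin{equation}\label{eq:Dyson}
\int_{B_\ell}\Big(|\nabla u|^2+\frac12V_N'|u|^2\Big)\ge\frac{4\pi\ao-o(1)}N\int\theta_\ell|u|^2.
\end{equation}
After scaling, it suffices to consider $u_N\ge0$ on $B_{N\ell}$ with mean square $1$ and with $\int2|\nabla u_N|^2+V'u_N^2$ bounded. By the Poincar\'e--Sobolev inequality, $u_N$ minus its mean is bounded in $L^6(B_{N\ell})$, so the mean tends to $1$. Along subsequences $u_N$ converges, weakly in $H^1_{\rm loc}$ and a.e., to some $u$ with $1-u\in\dot H^1$. Fatou's lemma and \eqref{eq:scat} give \eqref{eq:Dyson}.

Second, for large $N$, all $u\in\cQ$ and all sets $\cB$ of measure at most $N|B_\ell|=o(1)$,
\begin{equation}\label{eq:Poin}
(1-2\tau)\la u,Du\ra-(1-3\tau)\int_\cB|\nabla u|^2\ge c\|Qu\|^2-\tau\|u\|^2.
\end{equation}
Here $c$ is half the gap of $D_\infty$. Indeed, a normalized sequence violating \eqref{eq:Poin} is bounded in $\cQ$. Along a subsequence it converges to some $u$, weakly in $\cQ$ and strongly in $L^2$, and $\1_{\cB^c}\nabla u_N\rightharpoonup\nabla u$. The lower limit of the left side is then at least $(1-2\tau)\la u,D_\infty u\ra\ge c\|Q_\infty u\|^2$, a contradiction.

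\subsubsection*{Reduction to a mean-field potential}
Fix $x_2,\dots,x_N$ and let $u=\Psi(\cdot,x_2,\dots,x_N)$. Let $I_1$ be the set of $j\ge2$ such that $|x_j-x_k|\ge2\ell$ for all $k\notin\{1,j\}$. The balls $B_\ell(x_j)$ with $j\in I_1$ are disjoint, so $\varrho=N^{-1}\sum_{j\in I_1}\theta_\ell(\cdot-x_j)\le C(\log N)^3$. We apply \eqref{eq:Poin} to their union and \eqref{eq:Dyson} to each of them.

Let $r=N^{-1/4}$ and $\nu=\theta_\ell*\theta_\ell*\theta_r*\theta_r$. Replacing $\theta_\ell$ by $\nu$ in $\varrho$ changes $\int\varrho|u|^2$ by at most $C\|\varrho\|_\infty r\|\nabla|u|^2\|_1=o(1)\|u\|_{H^1}^2$. Let $I$ be the set of particles at distance at least $2\ell$ from all the others, so that $I\setminus\{1\}\subset I_1$. Summing over the particles, we obtain
\begin{multline}\label{eq:MF}
\dG(D)+\sum_{i<j}V_N'(x_i-x_j)\ge c\,\cN+2\tau\dG(D)-\tau N-o(1)(\dG(D)+N)\\
+(1-4\tau)\frac{4\pi\ao}N\sum_{i\ne j\in I}\nu(x_i-x_j).
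\end{multline}

\subsubsection*{Conclusion}
Since $\widehat\nu\ge0$, Onsager's inequality gives
\[
\frac1N\sum_{i\ne j\in I}\nu(x_i-x_j)\ge2\sum_{i\in I}(\nu*\ph^2)(x_i)-N\int(\nu*\ph^2)\ph^2-\nu(0).
\]
Here $\nu(0)\le CN^{3/4}$, $\nu*\ph^2\le C$, and $8\pi\ao\,\nu*\ph^2-U\to0$ in $L^{3/2}$. By Sobolev's inequality, $N-|I|\le C(N\ell^3)^{2/3}\dG(-\Delta)$. So the last term of \eqref{eq:MF} is at least
\[
(1-4\tau)\Big(\dG(U)-\frac N2\bar U\Big)-o(1)(\dG(D)+N).
\]
Adding $N\mu-\dG(U)$ to \eqref{eq:MF} completes the proof.
\end{proof}

\subsection{Conclusion of lower bound}
Fix Lipschitz functions $\chi_1,\chi_2\ge0$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $[0,1]$ and $\chi_1=0$ on $[2,\infty)$. For $\delta>0$ we put $\Psi^{(s)}=\chi_s(\cN/(\delta N))\Psi$.

\begin{lemma}\label{lem:loc}
Let $\eps>0$ be small and let $\cA$ be $\eps$-fine. If $\delta$ is small, depending on $\eps$ and $\cA$, then for large $N$ and all $\Psi$ in the form domain of $H_N$,
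\begin{gather}
\la H_N-E_N^0\ra_\Psi\ge(1-\eps)\la\cS\ra_{\Psi^{(1)}}+c\la\cN\ra_{\Psi^{(2)}}-\eps\|\Psi\|^2,\label{eq:loc1}\\
\la\cN\ra_{\Psi^{(1)}}\le C\la\cS+1\ra_{\Psi^{(1)}},\qquad\la\dG(R^\perp)\ra_{\Psi^{(1)}}\le\eps\la\cS+1\ra_{\Psi^{(1)}}.\label{eq:loc2}
\end{gather}
\end{lemma}

Lemma \ref{lem:low} follows from this, because $\la\cN\ra_\Psi=\la\cN\ra_{\Psi^{(1)}}+\la\cN\ra_{\Psi^{(2)}}$.

\begin{proof}
We choose $\delta$ so small that $C_\cA\cR\le\eps^2(\cN+1)$ on $\{\cN\le2\delta N\}$, with $C_\cA$ from Lemma \ref{lem:sq}. That lemma then gives \eqref{eq:loc2} and
\begin{equation}\label{eq:loc3}
\la\widetilde H-E_N^0\ra_{\Psi^{(1)}}\ge\la(1-C\eps^2)\cS-C\eps^2\ra_{\Psi^{(1)}}.
\end{equation}

\subsubsection*{Localization}
Let $\Phi^{(s)}=\chi_s((\cN+P_1+P_2)/(\delta N))\Psi$. The operator $\cN+P_1+P_2=2+\sum_{j\ge3}Q_j$ does not act on $x_1,x_2$. Hence $\int V_N(x_1-x_2)|\Psi|^2=\sum_s\int V_N(x_1-x_2)|\Phi^{(s)}|^2$, and likewise for $U_1+U_2$. We use \eqref{eq:sq} for $s=1$ and $V_N\ge V_N'$ for $s=2$. This gives
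\[
\la H_N\ra_\Psi\ge\la N\mu+\dG(D)\ra_\Psi+\frac{N-1}2\sum_sq_s(\Phi^{(s)}),
\]
where $q_1=v-\frac N{N-1}(U_1+U_2)$ and $q_2=NV_N'-\frac N{N-1}(U_1+U_2)$ are forms in $x_1,x_2$. The associated sesquilinear forms satisfy
\begin{equation}\label{eq:q}
|q_s(\psi,\Pi'\psi')|\le C_\cA N^{1/2}(\log N)^4\|\psi\|_{\cQ_2}\|\psi'\|_{\cQ_2}.
\end{equation}
For $s=1$ this follows from $\|G\eta_\alpha\|_{\cQ_2^*}\le C_\cA N^{1/2}$. For $s=2$ it follows from the Cauchy--Schwarz inequality, since $V_N'\le C(\log N)^3(-\Delta_x)$ and $\Pi'V_N'\Pi'\le C\|V_N'\|_1\le CN^{-1}(\log N)^4$.

The difference $\Phi^{(s)}-\Psi^{(s)}$ is obtained by applying to $\Psi$ a function of $\cN$ and $P_1+P_2$. This function commutes with $D_1+D_2$, is bounded by $C/(\delta N)$, and vanishes unless $P_1+P_2\ge1$ and $\cN\ge\delta N-2$. The forms $q_s$ change $\cN$ by at most two. So by \eqref{eq:q}, with $\1_\delta=\1(\cN\ge\delta N/2)$,
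\[
N|q_s(\Phi^{(s)})-q_s(\Psi^{(s)})|\le C_{\cA,\delta}N^{1/2}(\log N)^4\la\1_\delta(D_1+D_2+1)\ra_\Psi\le o(1)\la\1_\delta(\dG(D)+N)\ra_\Psi.
\]
Since $\dG(D)$ commutes with $\cN$, we have shown that
\begin{equation}\label{eq:IMS}
\la H_N\ra_\Psi\ge\la\widetilde H\ra_{\Psi^{(1)}}+\la H_N'\ra_{\Psi^{(2)}}-o(1)\sum_s\la\1_\delta(\dG(D)+N)\ra_{\Psi^{(s)}}.
\end{equation}

\subsubsection*{Absorbing the errors}
By \eqref{eq:sum} and Lemma \ref{lem:two}, $D_1^{1/2}(\Xi-Q_1)$ is bounded by $C_\cA$ on symmetric functions. It raises $\cN$ by at most two. Therefore
\[
\la\1_\delta(\dG(D)+N)\ra_{\Psi^{(1)}}\le\big\la2\cS+C_\cA N\1(\cN\ge\delta N/2-2)\big\ra_{\Psi^{(1)}}\le C_{\cA,\delta}\la\cS+1\ra_{\Psi^{(1)}},
\]
where we used \eqref{eq:loc2}. So the error with $s=1$ is absorbed in \eqref{eq:loc3}. On $\Psi^{(2)}$ we have $N\le\cN/\delta$. Lemma \ref{lem:lead}, with $\tau$ a small multiple of $\delta$, shows that the terms with $s=2$ in \eqref{eq:IMS} add up to at least $\la E_N^0+c\,\cN\ra_{\Psi^{(2)}}$. This proves \eqref{eq:loc1}.
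\end{proof}

\section{Upper bound}\label{sec:upp}

Together with Lemma \ref{lem:low}, the next lemma proves parts (i) and (ii) of Theorem \ref{thm:main}.

\begin{lemma}[Upper bound]\label{lem:upp}
We have $E_N\le E_N^0+o(1)$.
\end{lemma}

Our trial state has the form $\Psi=F\ph^{\otimes N}$. We regard $x_1,\dots,x_N$ as independent random variables with law $\ph^2\dd x$ and write $\bE$ for the expectation. Norms of functions such as $F$ refer to this law. The projections $Q$, $R$ and $\Pi$ act on them through the identification of $u$ with $u\ph$. In this representation $R$ and $\Pi$ have kernels bounded by $C_\cA$.

\subsection{Construction of the trial state}
For a small $\ell>0$, now independent of $N$, let $\Omega^\ell=(8\pi)^{-1}(|x|^{-1}-\ell^{-1})_+*G$ and
\[
k(x,y)=\Omega^\ell(x-y)-(\Omega^\ell*\ph^2)(x)-(\Omega^\ell*\ph^2)(y)+\int(\Omega^\ell*\ph^2)\ph^2.
\]
Then $k$ has mean zero in each variable, $k\ge-1$, and $\sup_y\bE\,k(\cdot,y)^2\le C\ell$. The function $s=\Omega-k$ and its gradient are bounded uniformly in $N$ and converge locally in measure. We put
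\[
J=f_Ne^{s/N}=(1-\omega_N)e^{\omega_N}e^{-k/N}.
\]
We will use that $1-t^2\le(1-t)e^t\le1$ for $0\le t\le1$.

\begin{lemma}\label{lem:mom}
If $\ell$ is small enough, then $\bE\prod_{i<j\le N'}J_{ij}^{30}\le C$ for all $N'\le N$.
\end{lemma}

\begin{proof}
We use a standard decoupling argument for U-statistics \cite{dlPG}. We have $J\le e^{-k/N}$, and $\sum_{i<j}k_{ij}$ is the average of $2\sum_{i\in I,j\notin I}k_{ij}$ over all $I\subset\{1,\dots,N'\}$. By Jensen's inequality it suffices to bound
\[
\bE\exp\Big(-60\sum_{i\in I}S(x_i)\Big),\qquad S(x)=\frac1N\sum_{j\notin I}k(x,x_j)\ge-1.
\]
Since $e^{-60t}\le1-60t+Ct^2$ for $t\ge-1$, integration over $(x_i)_{i\in I}$ bounds this by $\bE\exp(CN\|S\|^2)$. Here $\|\cdot\|$ is the norm of $L^2(\ph^2\dd x)$ and $C$ is independent of $\ell$. Now $S$ is a sum of at most $N$ independent centered vectors of norm at most $C\sqrt\ell/N$. So $\bE\|S\|\le C\sqrt{\ell/N}$, and the bounded differences inequality \cite{McD} gives
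\[
\mathbb P\big(\sqrt N\|S\|\ge C\sqrt\ell+t\big)\le e^{-t^2/(C\ell)},\qquad t>0.
\]
The claim follows for small $\ell$.
\end{proof}

By Lemma \ref{lem:two}, $\kappa-k\eta_0=s\eta_0-r_0$ converges in $\cQ_2$. Since $\kappa_\infty\ge0$, the limit is bounded below by $-C\sqrt\ell$ as an operator. We fix $\ell$ so that Lemma \ref{lem:mom} holds and $C\sqrt\ell\le1/16$.

Let $0<\eps\le1/16$. By the density of $\ph_\GP\cT$ we can approximate the limit in $\cQ_2$ by a real symmetric kernel of finite rank, which we then diagonalize. This yields $u_1,\dots,u_m\in\cT$ and numbers $\sigma_l\ge-1/8$, independent of $N$, with the following properties. The centered functions $u_l^\circ=u_l-\bE u_l$ are asymptotically orthonormal, and for large $N$
\begin{equation}\label{eq:ktilde}
\|\kappa-\widetilde\kappa\|_{\cQ_2}\le\eps,\qquad\text{where }\widetilde\kappa=(k+\sigma)\eta_0,\quad\sigma(x,y)=\sum_l\sigma_lu_l^\circ(x)u_l^\circ(y).
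\end{equation}
The variables $X_l=N^{-1/2}\sum_iu_l^\circ(x_i)$ converge in law to a standard Gaussian vector in $\R^m$. Let $0\le\chi\in C_c^\infty(\R^m)$ equal $1$ on the unit ball. For $b\ge1$ we define
\[
F=\Theta(X)F^0,\qquad F^0=\prod_{i<j}J_{ij},\qquad\Theta(X)=\chi(X/b)\exp\Big(-\frac12\sum_l\sigma_lX_l^2\Big).
\]
Since $\nabla f\in L^2$ and $\int Vf^2<\infty$, the function $\Psi=F\ph^{\otimes N}$ is in the form domain of $H_N$.

We claim that $\|F\|_2\ge c_\eps>0$ for large $b$ and $N$, with $c_\eps$ independent of $b$. By \eqref{eq:Om1} we have $\bE\sum_{i<j}\omega_N(x_i-x_j)^4\le C/N$. So with probability tending to one all $\omega_N(x_i-x_j)$ are at most $1/2$, and then
\[
\log F^0\ge-2\sum_{i<j}\omega_N(x_i-x_j)^2-\frac1N\sum_{i<j}k_{ij}.
\]
Both terms on the right, and $|X|$, are bounded in $L^1$. The claim follows from Markov's inequality.

Next, H\"older's inequality and Lemma \ref{lem:mom} give
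\[
\|F^0(\partial_l\Theta+\sigma_lX_l\Theta)(X)\|_2\le Cb^{-1}\big(\bE\,|\nabla\chi(X/b)|^4e^{|X|^2/4}\big)^{1/4}.
\]
By convergence in law, the upper limit of the right side is at most $C_\eps/b$. We can therefore fix $b=b(\eps)$ so that, for large $N$,
\begin{equation}\label{eq:cut}
\Big\|F^0\sum_l\nabla u_l(x_1)(\partial_l\Theta+\sigma_lX_l\Theta)(X)\Big\|_2\le\eps\|F\|_2.
\end{equation}

\subsection{Dependence on two particles}
The trial state does not depend on $\cA$, and neither do the constants $C_\eps$ below. Let $F^{1j}$ be the product defining $F$ with the factor $J_{1j}$ omitted, and let
\[
\Upsilon_{1j}=|F^{1j}-\Pi_{1j}F|+N^{-1}F^{1j}.
\]
We write $\|\cdot\|'_q$ for the $L^q$-norm in $x_3,\dots,x_N$ at fixed $x_1,x_2$.

\begin{lemma}\label{lem:dep}
We have $\la\cN\ra_\Psi\le C_\eps$ and $\la\cN^2\ra_\Psi\le C_\eps N^{14/15}$. If $\cA$ contains $u_1,\dots,u_m$, then there is a function $d\ge0$ such that
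\begin{equation}\label{eq:dep}
\|\Upsilon_{12}\|'_{10/3}\le N^{-1/2}(d(x_1)+d(x_2)),\qquad\bE\,d^2\le C_\eps\|R^\perp_1(k\eta_0)\|_2^2+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Write $F^{12}=\Theta(X)A(x_1)A(x_2)F'$, where $A(x)=\prod_{j\ge3}J(x,x_j)$ and $F'=\prod_{3\le i<j}J_{ij}$. Put
\[
\zeta(x)=N^{-1/2}\sum_{j\ge3}k(x,x_j),\qquad t=\frac1N+\sum_{i=1,2}\Big(\frac{\zeta(x_i)^2}N+\sum_{j\ge3}\omega_N(x_i-x_j)^2\Big).
\]
By \eqref{eq:Om1} and \eqref{eq:Om2}, the second and fourth moments of $\Omega(x-\cdot)$ and $k(x,\cdot)$ are bounded by $C$ and $CN$ respectively. Hence $\|t\|'_2\le C/N$. Since $\zeta/\sqrt N\ge-1$, we have for $i=1,2$
\[
0\le A(x_i)\le e,\qquad|A(x_i)-1+N^{-1/2}\zeta(x_i)|\le C\min(t,\sqrt t).
\]
Let $X'$ be $X$ without the terms $i=1,2$, and $\gamma(x)=u^\circ(x)\cdot\nabla\Theta(X')-\zeta(x)\Theta(X')$. Taylor's formula for $\Theta\in C_c^\infty$ gives
\[
\big|\Theta(X)A(x_1)A(x_2)-\Theta(X')-N^{-1/2}(\gamma(x_1)+\gamma(x_2))\big|\le C_\eps\min(t,\sqrt t)\le C_\eps t^{8/15}.
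\]
We have $\|t^{8/15}\|'_{15/4}\le CN^{-8/15}$, $\|F'\|'_{30}\le C$ and $\frac4{15}+\frac1{30}=\frac3{10}$. Therefore, in the norm $\|\cdot\|'_{10/3}$ and uniformly in $x_1,x_2$,
\begin{equation}\label{eq:exp}
F^{12}=F'\Big(\Theta(X')+N^{-1/2}(\gamma(x_1)+\gamma(x_2))\Big)+O_\eps(N^{-8/15}).
\end{equation}
Moreover
\begin{equation}\label{eq:J12}
\|F^{12}\|'_{10/3}+\|F'\gamma(x_1)\|'_{10/3}\le C_\eps,\qquad|F-F^{12}|\le CN^{-1}(1+\Omega(x_1-x_2))F^{12}.
\end{equation}
These bounds imply $\|Q_1F\|_2\le C_\eps N^{-1/2}$ and $\|Q_1Q_2F\|_2\le C_\eps N^{-8/15}$, which proves the first assertion. They also imply, in the same sense as \eqref{eq:exp},
\[
F^{12}-\Pi_{12}F=N^{-1/2}F'\big(R^\perp\gamma(x_1)+R^\perp\gamma(x_2)\big)+O_{\eps,\cA}(N^{-8/15}).
\]
Since $u_l\in\cA$, we have $R^\perp\gamma(x)=-\Theta(X')N^{-1/2}\sum_{j\ge3}k^\perp(x,x_j)$ with $k^\perp=R_1^\perp k$. The summands are independent and centered, so Rosenthal's inequality \cite{Ros} gives
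\[
\Big\|N^{-1/2}\sum_{j\ge3}k^\perp(x,x_j)\Big\|'_{15/4}\le C\|k^\perp(x,\cdot)\|_2+CN^{4/15-1/2}\|k^\perp(x,\cdot)\|_{15/4}.
\]
As $|k^\perp|\le\Omega+C_\cA$, the last term is at most $C_\cA N^{-1/30}$ by \eqref{eq:Om1}. Using $\|F'\|'_{30}\le C$ once more, we obtain \eqref{eq:dep} with $d(x)=C_\eps\|k^\perp(x,\cdot)\|_2+C_{\eps,\cA}N^{-1/30}$.
\end{proof}

\subsection{Conclusion of upper bound}

\begin{proof}[Proof of Lemma \ref{lem:upp}]
We take an $\eps$-fine space $\cA$ containing $u_1,\dots,u_m$. Since $k\eta_0$ converges in $L^2$, we can make $\limsup_N\bE\,d^2$ as small as we like by enlarging $\cA$. As $\|F\|_2\ge c_\eps$, we may thus assume that the terms $C_\eps\bE\,d^2$ below are at most $\eps^2\|\Psi\|^2$. By Lemma \ref{lem:dep} and the Cauchy--Schwarz inequality, $\la\cR\ra_\Psi\to0$.

\subsubsection*{The potential square}
We have $|F-(f_N\Pi)_{12}F|\le Cf_N(x_1-x_2)\Upsilon_{12}$ and $N\int V_Nf_N^2\le8\pi\ao$. So \eqref{eq:dep} and $\ph\le C$ give
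\begin{equation}\label{eq:Vsmall}
\la\cV\ra_\Psi\le C\bE\,d^2\le\eps^2\|\Psi\|^2.
\end{equation}

\subsubsection*{An approximate kinetic square}
Consider
\[
\Phi=\sqrt N\,\nabla_1F+N^{-1/2}\sum_{j\ge2}\nabla_1(k+\sigma)_{1j}\,\Pi_{1j}F.
\]
Let $\beta_{1j}=(1+\Omega+|\nabla\Omega|)(x_1-x_j)$. From $N\nabla_1J=-e^{s/N}(\nabla_1k+\omega_N\nabla_1s)$ and \eqref{eq:J12} we get
\[
|N(\nabla_1J_{1j})F^{1j}+(\nabla_1k_{1j})\Pi_{1j}F|+|F-\Pi_{1j}F|\le C\beta_{1j}\Upsilon_{1j}.
\]
Also $N^{-1/2}\sum_{j\ge2}\nabla_1\sigma_{1j}=\sum_l\sigma_lX_l\nabla u_l(x_1)+O_\eps(N^{-1/2})$. Hence $\Phi$ differs from the function in \eqref{eq:cut} by at most $C_\eps N^{-1/2}(F+\sum_j\beta_{1j}\Upsilon_{1j})$. By the Cauchy--Schwarz inequality and symmetry,
\[
\frac1N\bE\Big(\sum_{j\ge2}\beta_{1j}\Upsilon_{1j}\Big)^2\le\bE\,\beta_{12}^2\Upsilon_{12}^2+N\,\bE\,\beta_{12}^{10/7}\beta_{13}^{4/7}\Upsilon_{12}^2.
\]
The first term is at most $C\bE\,d^2$, because the expectation of $\beta_{12}^2$ in either variable is at most $CN$. In the second term we apply H\"older's inequality in $x_3,\dots,x_N$ with exponents $5/2$ and $5/3$. By \eqref{eq:Om2}, the expectation of $\beta^{10/7}$ in either variable is bounded. So this term is also at most $C\bE\,d^2$, by \eqref{eq:dep}. We conclude that
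\begin{equation}\label{eq:Phi}
\|\Phi\|_2\le3\eps\|\Psi\|.
\end{equation}

\subsubsection*{Comparison with $\cS$}
We have $\la\cS\ra_\Psi=N\|\partial_1\Xi\Psi\|^2$ and
\begin{equation}\label{eq:diff}
\sqrt N\,\partial_1\Xi\Psi-\Phi\,\ph^{\otimes N}=\sqrt N(\partial\kappa)_1\Psi+N^{-1/2}\sum_{j\ge2}T_{1j}\Psi,
\end{equation}
where $T=\sum_\alpha|t_\alpha\ra\la\eta_\alpha|$ and
\[
t_\alpha=\partial_1w_\alpha-\eta_\alpha\nabla_1(k+\sigma)=\Omega\,\partial_1\eta_\alpha+\eta_\alpha\nabla_1(s-\sigma)-\partial_1r_\alpha.
\]
Lemma \ref{lem:two} gives $\|t_\alpha\|_2\le C_{\eps,\cA}$, and \eqref{eq:ktilde} gives $\|t_0\|_2\le C\eps$. We split $T_{1j}=Q_jT_{1j}+P_jT_{1j}$ and estimate the first part by \eqref{eq:sum}. Since $k+\sigma$ has mean zero in its second variable, $P_jT_{1j}\Psi=-(\partial\widetilde\kappa R)_1P_j\Psi$. Therefore
\[
N^{-1/2}\sum_{j\ge2}P_jT_{1j}\Psi=-\sqrt N(\partial\widetilde\kappa R)_1(1-\cN/N)\Psi.
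\]
This nearly cancels the first term on the right of \eqref{eq:diff}, because $\|\partial(\kappa-\widetilde\kappa R)\|_\op\le C\eps$ by \eqref{eq:fine} and \eqref{eq:ktilde}. Altogether, the norm of \eqref{eq:diff} is at most
\[
C\eps\|(\cN+1)^{1/2}\Psi\|+C_{\eps,\cA}N^{-1/2}\|(\cN+1)\Psi\|,
\]
and the last term tends to zero by Lemma \ref{lem:dep}.

\subsubsection*{Conclusion}
With \eqref{eq:Phi} we get $\la\cS\ra_\Psi\le C\eps^2\la\cN+1\ra_\Psi$. For small $\eps$, \eqref{eq:coer} then gives $\la\cS\ra_\Psi\le C\eps^2\|\Psi\|^2$. Since $H_N=\widetilde H+\cV$, the bounds \eqref{eq:id} and \eqref{eq:Vsmall} yield $E_N\le E_N^0+C\eps^2$ for large $N$. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Excitation spectrum and depletion}\label{sec:spec}

\subsection{Compactness}

\begin{lemma}\label{lem:comp}
Let $\Psi_N$ be normalized, with $\la H_N-E_N\ra_{\Psi_N}$ bounded. Then $\bU_N\Psi_N$ is relatively compact in $\cF(\gH)$. If it converges to $\xi$ along a subsequence, then $\xi\in\cF_+$ and, along that subsequence,
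\[
\la\xi,\bH\xi\ra\le\liminf\la H_N-E_N\ra_{\Psi_N}.
\]
\end{lemma}

\begin{proof}
In this proof $C$ may depend on the energy bound. We apply Lemma \ref{lem:loc} and use $E_N=E_N^0+o(1)$. This gives
\[
\|\Psi_N-\Psi_N^{(1)}\|^2\le\|\Psi_N^{(2)}\|^2\le\frac C{\delta N},\qquad\la\cN\ra_{\Psi_N}\le C,\qquad\la\dG(R^\perp)\ra_{\Psi_N^{(1)}}\le C\eps.
\]
So $\bU_N\Psi_N$ lies within $C\sqrt\eps+o(1)$ of the finite-dimensional space of vectors with at most $1/\eps$ particles, all in $R_\infty\gH$. This proves relative compactness and $\xi\in\cF_+$.

Let $y\in\gH_+$ be real and $a_0=a(\ph)$. Taking the scalar product with $y$ in $x_1$ gives, on symmetric functions,
\[
\sqrt N\la y|_1\Xi=a((1+\kappa)y)+\frac1Na^*(\kappa y)a_0a_0+\frac{\sqrt2}N\sum_{\alpha\ge1}a^*(w_\alpha y)a_0a(\psi_\alpha).
\]
We apply this to $\Psi_N^{(1)}$ with $y=Qy_j$, and map the result to Fock space by the $(N-1)$-particle analogue of $\bU_N$, built on the same $\ph$. Then $a_0a_0$ becomes $\sqrt{(N-\cN)(N-\cN-1)}$, and the last sum is $O(N^{-1/2})$ in each sector of fixed particle number. So the resulting vectors converge to $c_j\xi$ in each sector. The vectors $D^{-1/2}y_j$ converge to the orthonormal vectors $v_j$. Hence Bessel's inequality and Fatou's lemma give
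\[
\sum_{j\le j_0}\|c_j\xi\|^2\le\liminf\la\cS\ra_{\Psi_N^{(1)}}
\]
for every $j_0$. We conclude by \eqref{eq:loc1}, letting $j_0\to\infty$ and $\eps\to0$.
\end{proof}

Applying Lemma \ref{lem:comp} to linear combinations of the first $j$ eigenfunctions gives
\begin{equation}\label{eq:liminf}
\liminf\big(\lambda_j(H_N)-E_N\big)\ge\lambda_j(\bH).
\end{equation}
From now on $\Psi_N$ is a normalized ground state. It is unique up to a phase for large $N$, by \eqref{eq:liminf}, so it is a multiple of a real function. By Lemma \ref{lem:comp} we can choose the phases so that $\bU_N\Psi_N\to\xi_0$.

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(iii)}]
We have $N-\la\ph,\gamma_N\ph\ra=\la\cN\ra_{\Psi_N}$. By \eqref{eq:xi0} and $\bU_N\Psi_N\to\xi_0$, it suffices to show that $\cN$ is uniformly integrable. Lemma \ref{lem:loc} gives $\la\cS\ra_{\Psi_N^{(1)}}+\la\cN\ra_{\Psi_N^{(2)}}\le C\eps$. Let $\theta=\chi_2(\cN/p)$ with $p\ge1$. The parts of $\Xi$ that do not commute with $\cN$ raise it by one or two. So \eqref{eq:sum} gives
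\[
N\|\Xi\theta\Psi_N^{(1)}\|^2\le2N\|\Xi\Psi_N^{(1)}\|^2+C_\cA p^{-2}\la\cN+1\ra_{\Psi_N}\le C\eps+C_\cA p^{-2}.
\]
We insert this in \eqref{eq:coer} for $\theta\Psi_N^{(1)}$, absorb $\cR$ as in the proof of Lemma \ref{lem:loc}, and use $\|\theta\Psi_N\|^2\le C/p$. The result is
\[
\limsup\la\theta^2\cN\ra_{\Psi_N}\le C\eps+Cp^{-1}+C_\cA p^{-2}.
\]
It remains to let $p\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(iv)}]
In view of \eqref{eq:liminf} we only need an upper bound. For $u\in\cT$ let $u^\circ=u-\int u\ph^2$, $X_u=N^{-1/2}\sum_iu^\circ(x_i)$ and $\psi_u=Q_\infty(u\ph_\GP)$. Under $\bU_N$, multiplication by $X_u$ becomes the restriction of the self-adjoint operator
\[
a^*(u^\circ\ph)\sqrt{(1-\cN/N)_+}+\sqrt{(1-\cN/N)_+}\,a(u^\circ\ph)+N^{-1/2}\dG(Qu^\circ Q).
\]
This converges to $\phi(\psi_u)=a^*(\psi_u)+a(\psi_u)$ on vectors with finitely many particles, which form a core. So the unitary groups converge strongly \cite[Theorems VIII.21 and VIII.25]{RS}, and
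\[
\bU_Ne^{iX_u}\Psi_N\to\xi(\psi_u),\qquad\text{where }\xi(\psi)=e^{i\phi(\psi)}\xi_0.
\]
The functions $e^{iX_u}\Psi_N$ lie in the form domain of $H_N$. The eigenvalue equation for $\Psi_N$ gives
\[
\big\la e^{iX_u}\Psi_N,(H_N-E_N)e^{iX_{u'}}\Psi_N\big\ra=\Big\la e^{iX_u}\Psi_N,\frac1N\sum_i(\nabla u\cdot\nabla u')(x_i)\,e^{iX_{u'}}\Psi_N\Big\ra.
\]
Since $\la\cN\ra_{\Psi_N}\le C$, the average over $i$ may be replaced in the limit by $\int\ph_\GP^2\nabla u\cdot\nabla u'=\la\psi_u,D_\infty\psi_{u'}\ra$. On the other hand, $c_j\xi(\psi)=i\la y_j,\psi\ra\xi(\psi)$ for real $\psi\in Q_\infty\cQ$, and hence
\begin{equation}\label{eq:coh}
\la\xi(\psi),\bH\xi(\psi')\ra=\la\psi,D_\infty\psi'\ra\la\xi(\psi),\xi(\psi')\ra.
\end{equation}
Thus the Gram matrix and the energy matrix of finitely many trial states $e^{iX_u}\Psi_N$ converge to those of the vectors $\xi(\psi_u)$.

By \eqref{eq:coh} and the density of $\ph_\GP\cT$, the closed span of the $\xi(\psi_u)$ in the form norm of $\bH$ contains $\xi(\psi)$ for every finite sum $\psi=\sum_jt_jD_\infty^{-1/2}v_j$ with real $t_j$. Such a vector is a multiple of the coherent state $\exp(i\sum_jt_j\se_j^{-1}c_j^*)\xi_0$. Differentiating in the $t_j$ at zero shows that the closed span contains all eigenvectors of $\bH$. The min-max principle now gives $\limsup(\lambda_j(H_N)-E_N)\le\lambda_j(\bH)$.
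\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GP}]
With $\rho=|u|^2$,
\[
\cE_\GP(u)-\cE_N(u)=\frac14\int\|\rho(\cdot+z)-\rho\|_2^2\,\dd G(z).
\]
For $u=\ph_N$ the integrand is at most $C\min(1,|z|^2)$, because $\ph_N^2$ is bounded in $H^1$. For $u=\ph_\GP$ it is at least $c\min(1,|z|^2)$. Indeed, it is continuous and positive for $z\ne0$, it tends to $2\|\rho\|_2^2$ at infinity, and near zero it is asymptotic to the positive definite form $\|z\cdot\nabla\rho\|_2^2$. Put
\[
\vartheta_N=\int\min(1,|z|^2)\,\dd G(z)=\int_0^12t\,g(\{|x|>Nt\})\,\dd t.
\]
The variational principle and \eqref{eq:GPgap} then give
\begin{equation}\label{eq:theta}
c\,\vartheta_N\le e_\GP-\eH\le C\vartheta_N,\qquad\|Q-Q_\infty\|_\op^2=\|Q_\infty\ph_N\|^2\le C\vartheta_N.
\end{equation}
Since $\vartheta_N\ge g(\{|x|>N\})$, the sequence $N\vartheta_N$ is bounded if and only if \eqref{eq:tail} holds. It tends to zero if $g(\{|x|>t\})=o(t^{-1})$.

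Each of \eqref{eq:old1} and \eqref{eq:old2} implies $E_N\ge Ne_\GP-C$. By Theorem \ref{thm:main}(i) and \eqref{eq:theta}, this forces $N\vartheta_N\le C$. Conversely, \eqref{eq:theta} gives, for normalized symmetric $\Psi$,
\[
\big|\la\dG(Q_\infty)\ra_\Psi^{1/2}-\la\cN\ra_\Psi^{1/2}\big|\le C(N\vartheta_N)^{1/2}.
\]
Together with \eqref{eq:theta} and Theorem \ref{thm:main}, this proves the remaining assertions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCOS1} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and B. Schlein, \emph{The Lee--Huang--Yang energy for a dilute gas of hard spheres: an upper bound}, arXiv:2603.13084.

\bibitem{BBCOS2} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and B. Schlein, \emph{Lee--Huang--Yang energy for dilute Bose gases: an upper bound for general potentials}, arXiv:2609.25314.

\bibitem{BCOPS} G. Basti, S. Cenatiempo, A. Olgiati, G. Pasqualetti and B. Schlein, \emph{A second order upper bound for the ground state energy of a hard-sphere gas in the Gross--Pitaevskii regime}, Commun. Math. Phys. 399 (2023).

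\bibitem{BBCS1} C. Boccato, C. Brennecke, S. Cenatiempo and B. Schlein, \emph{Optimal rate for Bose--Einstein condensation in the Gross--Pitaevskii regime}, Commun. Math. Phys. 376 (2020).

\bibitem{BBCS2} C. Boccato, C. Brennecke, S. Cenatiempo and B. Schlein, \emph{Bogoliubov theory in the Gross--Pitaevskii limit}, Acta Math. 222 (2019).

\bibitem{BBCO} C. Brennecke, M. Brooks, C. Caraci and J. Oldenburg, \emph{A short proof of Bose--Einstein condensation in the Gross--Pitaevskii regime and beyond}, Ann. Henri Poincar\'e (2025), arXiv:2401.00784.

\bibitem{BSS1} C. Brennecke, B. Schlein and S. Schraven, \emph{Bose--Einstein condensation with optimal rate for trapped bosons in the Gross--Pitaevskii regime}, Math. Phys. Anal. Geom. 25 (2022).

\bibitem{BSS2} C. Brennecke, B. Schlein and S. Schraven, \emph{Bogoliubov theory for trapped bosons in the Gross--Pitaevskii regime}, Ann. Henri Poincar\'e 23 (2022).

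\bibitem{BFS} B. Brietzke, S. Fournais and J. P. Solovej, \emph{A simple 2nd order lower bound to the energy of dilute Bose gases}, Commun. Math. Phys. 376 (2020).

\bibitem{Brooks} M. Brooks, \emph{Diagonalizing Bose gases in the Gross--Pitaevskii regime and beyond}, arXiv:2310.11347.

\bibitem{dlPG} V. H. de la Pe\~na and E. Gin\'e, \emph{Decoupling: From Dependence to Independence}, Springer, 1999.

\bibitem{Dyson} F. J. Dyson, \emph{Ground-state energy of a hard-sphere gas}, Phys. Rev. 106 (1957).

\bibitem{FS1} S. Fournais and J. P. Solovej, \emph{The energy of dilute Bose gases}, Ann. of Math. 192 (2020).

\bibitem{FS2} S. Fournais and J. P. Solovej, \emph{The energy of dilute Bose gases II: the general case}, Invent. Math. 232 (2023).

\bibitem{GS} P. Grech and R. Seiringer, \emph{The excitation spectrum for weakly interacting bosons in a trap}, Commun. Math. Phys. 322 (2013).

\bibitem{GMS} M. G. Grillakis, D. Margetis and S. Sorokanich, \emph{Many-body excitations in trapped Bose gas: a non-Hermitian view}, arXiv:2106.02152.

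\bibitem{Jastrow} R. Jastrow, \emph{Many-body problem with strong forces}, Phys. Rev. 98 (1955).

\bibitem{LNSS} M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, \emph{Bogoliubov spectrum of interacting Bose gases}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{LS} E. H. Lieb and R. Seiringer, \emph{Proof of Bose--Einstein condensation for dilute trapped gases}, Phys. Rev. Lett. 88 (2002).

\bibitem{LSY} E. H. Lieb, R. Seiringer and J. Yngvason, \emph{Bosons in a trap: a rigorous derivation of the Gross--Pitaevskii energy functional}, Phys. Rev. A 61 (2000).

\bibitem{LY} E. H. Lieb and J. Yngvason, \emph{Ground state energy of the low density Bose gas}, Phys. Rev. Lett. 80 (1998).

\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}, in Surveys in Combinatorics, Cambridge University Press, 1989.

\bibitem{NNRT} P. T. Nam, M. Napi\'orkowski, J. Ricaud and A. Triay, \emph{Optimal rate of condensation for trapped bosons in the Gross--Pitaevskii regime}, Anal. PDE 15 (2022), arXiv:2001.04364.

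\bibitem{NT} P. T. Nam and A. Triay, \emph{Bogoliubov excitation spectrum of trapped Bose gases in the Gross--Pitaevskii regime}, J. Math. Pures Appl. 176 (2023), arXiv:2106.11949.

\bibitem{OAI} OpenAI, \emph{Ground-state condensation in the dilute hard-sphere gas} and \emph{Quantum depletion and momentum distribution in the dilute hard-sphere Bose gas}, preprints (2026), github.com/openai/math.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics I: Functional Analysis}, Academic Press, 1980.

\bibitem{RT} L. Reichmann and A. Triay, \emph{On the spherical symmetry and finite-range assumptions of the interaction potential in the low energy study of dilute Bose gases}, arXiv:2607.00859.

\bibitem{Ros} H. P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. 8 (1970).

\bibitem{Shale} D. Shale, \emph{Linear symmetries of free boson fields}, Trans. Amer. Math. Soc. 103 (1962).

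\bibitem{Simon} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.

\end{thebibliography}

\end{document}
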